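\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath}
\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\sg}{\mathfrak{s}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Pairs of Primes Differing by a Product of Powers of Two, Three and Five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The theorems of Zhang [22] and Maynard [12] on bounded gaps imply that there
is a finite set $S$ of primes such that infinitely many pairs of primes $p,p'$
have a difference composed entirely of primes from $S$. This is the Twin Prime
Conjecture for the ring obtained from $\Z$ by inverting the members of $S$,
since on dividing $p$ and $p'$ by the unit $(p-p')/2$ we get prime elements
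differing by $2$. One would like to invert as few primes as possible.

The Polymath project [16] showed that every admissible $k$-tuple with $k=50$
has infinitely many translates containing two primes. This gives a gap of at
most $246$, so that the primes up to $113$ will serve for $S$. The tuple may be
varied, but all its differences can be composed of primes from $S$ only if $S$
contains every prime up to $k$. To reach $S=\{2,3,5\}$ in this way one would
need $k\le 6$, which is available under the Elliott--Halberstam Conjecture
(Maynard [12]) but is far from what is known. Bounds for exceptional sets do
not help either, since only $O((\log x)^3)$ differences up to $x$ are allowed.
The circle method has been applied to some thin sequences, by Br\"udern and
Perelli [3] and by Khalfalah and Pintz [10]. However the sequences in [3] are
much denser than ours, while those in [10] are sums of many powers of two.

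We shall show that three primes are enough, and that two very nearly suffice.
Here, and throughout, $\ell$ denotes a prime.

\begin{theorem}
For every positive integer $h$ coprime to $6$ there are infinitely many pairs
of primes with $p-p'=2^a3^b5^ch$.
\end{theorem}
\begin{theorem}
Fix $\eta>0$ and $r>0$. All but $O((\log x)^{\eta})$ of the positive integers
$h\le x$ which satisfy
\begin{equation}\label{cond}
(h,6)=1,\qquad \sum_{\ell|h}\ell^{-1/2}\le r,
\end{equation}
have a multiple $2^a3^bh$ which is a difference of two primes.
\end{theorem}

By Theorem 1, every non-zero element of $\Z[1/30]$ is a difference, and hence
also a sum, of two prime elements in infinitely many ways. Thus the Twin Prime
and Goldbach Conjectures hold in this ring. Theorem 2 bounds the exceptions to
Goldbach's Conjecture in $\Z[1/6]$. The inequality in (\ref{cond}) holds for
every $h$ with at most $r$ distinct prime factors, and for all but a proportion
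$O(1/r)$ of all integers. Both theorems follow from the next result.

\begin{theorem}
Fix $\eta>0$ and $r>0$, and let $N$ be sufficiently large. Let $\cl{H}$ be a
set of at least $(\log N)^{\eta}$ positive integers $h\le N^{1/1000}$
satisfying (\ref{cond}). Then there are $\gg N\#\cl{H}$ pairs of primes
$p,p'\in(N,2N]$ for which $p-p'=2^a3^bh$ with $h\in\cl{H}$.
\end{theorem}

The upper bound sieve shows that this is the right order of magnitude. Our
argument does not allow $\cl{H}$ to be a single integer, and we do not know
whether $p-p'=2^a3^b$ has infinitely many solutions.

In \S 2 we shall define a random integer $u$ of the shape $2^a3^bh$. Write
$e(x)=\exp(2\pi ix)$ and
\[T(\alpha)=\E\,e(u\alpha).\]
Since $2u$ and $3u$ have the same shape as $u$, it is enough to find two primes
among $n,n+u,n+2u,n+3u$. We therefore consider the Hermitian matrix
$M(\alpha)$ with zero diagonal and with entries $T((i-j)\alpha)$ for distinct
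$i,j\in\{0,1,2,3\}$. Adding the identity gives the mean of the positive
semi-definite matrices $(e((i-j)u\alpha))$, so the eigenvalues of $M(\alpha)$
are at least $-1$, whatever the distribution of $u$. Positivity of this kind
was used by Bombieri and Davenport [1]. Let
\[\cl{E}=\{\alpha\in\mathbb{R}/\Z:\ M(\alpha)\mbox{ has an eigenvalue below }
-2/5\}.\]
We shall prove the following estimate in \S 8.

\begin{lemma}
We have ${\rm meas}(\cl{E})\le N^{-0.61}$ for sufficiently large $N$.
\end{lemma}

We combine this with Vinogradov's bound on the minor arcs, and with a mean
square estimate from the sieve. That plan comes from the work of Linnik [11]
and Gallagher [5] on sums of two primes and powers of two. In that problem
Heath-Brown and Puchta [7], and Pintz and Ruzsa [15], bound the measure by
exponential moments and remove the main term from the mean square, and we shall
do both. However they have several powers of two, of which two are spent on the
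mean square, whereas we have only one factor $T(\alpha)$. We get round this in
\S\S 4 and 5 by a form of the densification method of Conlon, Fox and Zhao [4],
which Tao and Ziegler [20] and Shao [19] have applied to progressions of primes
with small difference.

We shall need one recent result. A preprint of OpenAI [14] proves that no
Dirichlet $L$-function has a zero with real part greater than $7/8$. This is
used only for Lemma 6, and any fixed zero-free half-plane would serve our
purpose.

As to notation, we put $L=\log N$, $I=(N,2N]$ and $\ep=1/1000$. We suppose, as
we may, that $\eta\le 1$, and set $t=2+\lceil 2/\eta\rceil$. There will be two
large integer parameters $k$ and $y$. We choose $k$ in terms of $\eta$ and $r$,
then $y$ in terms of $k,\eta,r$, and finally take $N$ large in terms of all of
these. Implied constants may depend on $\eta$ and $r$, and any dependence on
$k$ or $y$ is shown by a subscript. We write $\delta=y^{-1/(6t)}$.

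\section{The Choice of Differences}

Let $K\ge 2$ be a constant depending only on $\eta$, to be specified in \S 3.
We first find a power $m$ of $y!$ for which
\begin{equation}\label{rom}
\sum_{n\nmid m}\frac{(n,m)}{n^2}(\log 2n)^{K+1}\ll y^{-1/3}.
\end{equation}
Write $n=n_1n_2$, where $n_1$ is composed of primes up to $y$ and $n_2$ of
primes exceeding $y$. Then $(n,m)\le n_1$, and
\[\sum_{n_1}\frac{(\log 2n_1)^{K+1}}{n_1}\ll(\log y)^{K+1}
\prod_{\ell\le y}(1-\ell^{-1+1/\log y})^{-1}\ll(\log y)^{K+4}.\]
If $n_2>1$ then $n_2>y$, so such terms contribute
$O(y^{-1/2}(\log y)^{K+4})$ to (\ref{rom}). The terms with $n_2=1$ are bounded
by a tail of the convergent series above, and contribute at most $1/y$ if $m$
is a high enough power of $y!$. We fix such an $m$.

Let $W$ be the product of the primes dividing $6(2^m-1)$. Every prime up to $y$
divides $W$. Put $g_1=2^m$ and $g_2=3^{\phi(W)}$, so that
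$g_1\equiv g_2\equiv 1\pmod{W/6}$. Choose positive integers $A,B$ such that
$G=g_1^A$ satisfies
\[G\le g_2^B\le G^{1+\ep}.\]
Let $R=24\ep^{-5}$, and choose integers $D_0,\ldots,D_R$, depending only on
$y$, such that $D_0$ is sufficiently large and $D_{i+1}$ is a multiple of
$D_i/\ep$ exceeding $G^{D_i/\ep}$.

By a box of size $D$ we mean a set of integer pairs $(a,b)$ given by
\[xDA<a\le(x+1)DA,\qquad x'DB<b\le(x'+1)DB,\]
with integers $x,x'\ge 0$. Let $\cl{T}$ be the union of the boxes of size $D_R$
for which
\[x+x'<n_0=\left[\frac{(1-3\ep)L}{D_R\log G}\right].\]
Then $\#\cl{T}\gg_y L^2$, and $g_1^ag_2^b\le N^{1-2\ep}$ on $\cl{T}$. Some
residue class modulo $W$ contains at least $\#\cl{H}/W$ elements of $\cl{H}$.
We choose $h$ uniformly from these, choose $(a,b)$ independently and uniformly
from $\cl{T}$, and set
\[u=hg_1^ag_2^b.\]
Thus $u\le N^{1-\ep}$, and $u$ lies in a fixed class $u_0$ modulo $W$, with
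$6|u_0$.

Let $u'$ be an independent copy of $u$. For every integer $z$ we have
\begin{equation}\label{point}
\Prob(u=z)\ll_y\frac{1}{L^2\#\cl{H}}\le L^{-2-\eta},\qquad
\Prob(u+u'=z)\ll_y L^{-3-\eta}.
\end{equation}
The first bound holds because $u$ determines $h,a$ and $b$. For the second, one
of $u,u'$ must lie in $[z/2,z]$. This leaves at most one $a$ for each $h$ and
$b$, and so has probability $O_y(1/L)$. The other summand is then determined.

To control the singular series we put
\[\sg(n)=\sum_{\ell|n,\ \ell\nmid W}\frac{(\log\ell)^K}{\ell}\quad(n\ne0),
\qquad \sg(0)=0.\]
For $n\neq 0$ we may expand the product below according to the largest prime
used, and Mertens' theorem then gives
\begin{equation}\label{prod}
\prod_{\ell|n,\ \ell\nmid W}\left(1+\frac{K}{\ell}\right)-1\ll\sg(n).
\end{equation}
If $|n|\le N^2$ the primes $\ell>L^2$ contribute $O((\log L)^K/L)$ to $\sg(n)$,
and hence $\sg(n)\ll(\log L)^K$.

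We estimate the mean of $\sg(du+z)$, for $1\le|d|\le3$ and $|z|\le N$, in the
manner of Romanoff [17]. Primes not dividing $W$ exceed $y$, so those which
divide $h$ contribute $O(y^{-1/3})$, by (\ref{cond}). Now fix $h$, suppose that
$\ell\nmid Wh$, and let $e_{\ell}$ be the order of $2$ modulo $\ell$. Then
$e_{\ell}\nmid m$. For each $b$ the condition $\ell|du+z$ confines $a$ to at
most one class modulo $e_{\ell}/(e_{\ell},m)$, and so it has probability at
most
\[\frac{(e_{\ell},m)}{e_{\ell}}+O_y(L^{-1}).\]
The error terms for $\ell\le L^2$ contribute $O_y((\log L)^K/L)$. The primes
with $e_{\ell}=n$ divide $2^n-1$ and are congruent to $1$ modulo $n$. There are
at most $n$ of them, whence
\[\sum_{e_{\ell}=n}\frac{(\log\ell)^K}{\ell}\ll
\sum_{j\le n}\frac{(\log 2jn)^K}{jn}\ll\frac{(\log 2n)^{K+1}}{n}.\]
In view of (\ref{rom}) we have proved the following.

\begin{lemma}
If $1\le|d|\le3$ and $|z|\le N$ then $\E\,\sg(du+z)\ll y^{-1/3}$.
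\end{lemma}

\section{The Sieve Weights}

For a smooth real function $F$ of compact support, with $F(0)=1$, we write
\[C(F)=\int_0^{\infty}F'(x)^2dx,\qquad
\nu_F(n)=\frac{\phi(W)L}{WC(F)}
\Big(\sum_{q|n}\mu(q)F\Big(\frac{\log q}{L}\Big)\Big)^2.\]
We use two such functions. The first, $F_0$, vanishes for $x\ge10^{-4}/t$. The
second, $F_1$, vanishes for $x\ge0.1245$ and has $C(F_1)\le8.05$. It can be
obtained by smoothing $1-x/0.1245$. Call the corresponding weights $\nu_0$ and
$\nu_1$. For primes $p\in I$ we then have
\begin{equation}\label{major}
\frac{\phi(W)}{W}\log p\ll\nu_0(p),\qquad
\frac{\phi(W)}{W}\log p\le8.1\,\nu_1(p).
\end{equation}

We need a correlation estimate of Goldston--Y\i ld\i r\i m type. The method is
that of Green and Tao [6; Appendix D] and Polymath [16; Lemma 4.1], but we give
the details, since two different sieve levels occur.

\begin{lemma}
Let $\nu^{(1)},\ldots,\nu^{(l)}$ be at most $4t$ weights, of which at most four
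are $\nu_1$ and the rest are $\nu_0$. Let $I'\subseteq(N/2,3N]$ be an interval,
and suppose that $|z_i|\le N/4$ and $(v+z_i,W)=1$ for each $i$. If the integers
$z_i$ are distinct then
\[\frac{W}{N}\sum_{\substack{n\in I'\\ n\equiv v\ ({\rm mod}\ W)}}
\prod_{i\le l}\nu^{(i)}(n+z_i)=\frac{|I'|}{N}
+O\Big(\frac1y+\sum_{i<j}\sg(z_i-z_j)\Big).\]
If they take $l-\kappa$ distinct values, the left-hand side is
$O_y(L^{\kappa}(\log L)^K)$.
\end{lemma}

We expand the squares, obtaining conditions $q_i,q_i'|n+z_i$. The number of $n$
satisfying these is $|I'|/W$ times a product of local densities, with an error
$O(1)$. The density is zero unless the $q_i,q_i'$ are coprime to $W$. There are
at most $N^{0.997}$ choices for the divisors, since
$8(0.1245+10^{-4})<0.997$, so the errors are negligible.

For each function $F$ that occurs we write
\[F(x)=\int_{-\infty}^{\infty}\widetilde{F}(\xi)e^{-(1+i\xi)x}d\xi,\]
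with $\widetilde{F}$ rapidly decreasing. Put $s_j=(1+i\xi_j)/L$ and
$s_j'=(1+i\xi_j')/L$. The sum over the divisors becomes an integral of
$\prod_{\ell\nmid W}E_{\ell}$, where
\[E_{\ell}=1-\frac{1}{\ell}\sum_{\cl{C}}
\Big(1-\prod_{j\in\cl{C}}(1-\ell^{-s_j})(1-\ell^{-s_j'})\Big).\]
Here $\cl{C}$ runs over the classes into which the indices are divided by
congruence of the $z_j$ modulo $\ell$. Since $E_{\ell}=1+O(\ell^{-1-1/L})$ the
product is $O(L^{O(1)})$, and we may restrict all the variables $\xi_j,\xi_j'$
to $[-L^{1/2},L^{1/2}]$ with negligible error.

Let $\zeta_W$ be the zeta-function with the Euler factors at $\ell|W$ removed,
and set
\[Z=\prod_{\cl{C}}\prod_{\cl{V}}\zeta_W(1+s_{\cl{V}})^{(-1)^{\#\cl{V}}}.\]
In this product the classes $\cl{C}$ are defined by equality of the $z_j$,
while $\cl{V}$ runs over the non-empty selections from the variables $s_j,s_j'$
with $j\in\cl{C}$, and $s_{\cl{V}}$ is the sum of those selected. If $\ell$
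divides no non-zero difference $z_i-z_j$, the ratio of $E_{\ell}$ to the Euler
factor of $Z$ is $1+O(\ell^{-2})$. In any case the ratio differs from $1$ by at
most $K/\ell$, for a suitable $K$ depending only on $t$. This is our choice of
$K$. By (\ref{prod}) we have
\[\prod_{\ell\nmid W}E_{\ell}=
Z\Big\{1+O\Big(\frac1y+\sum_{i<j}\sg(z_i-z_j)\Big)\Big\}.\]

In our range $\zeta_W(1+s)=\{1+O_y(L^{-1/2})\}\phi(W)/(Ws)$. Since
$\sum_{\cl{V}}(-1)^{\#\cl{V}}=-1$ for each class, it follows that
\[Z=\{1+O_y(L^{-1/2})\}\Big(\frac{W}{\phi(W)L}\Big)^{l-\kappa}
\prod_{\cl{C}}\prod_{\cl{V}}(Ls_{\cl{V}})^{(-1)^{1+\#\cl{V}}}.\]
The final product is bounded by a polynomial in the $|\xi_j|$ and $|\xi_j'|$,
because $|Ls_{\cl{V}}|\ge1$. This gives the second assertion of the lemma. When
$\kappa=0$ we extend the integrals to infinity again and use the identity
\[\iint\widetilde{F}(\xi)\widetilde{F}(\xi')
\frac{(1+i\xi)(1+i\xi')}{2+i\xi+i\xi'}d\xi\,d\xi'=C(F).\]
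The first assertion follows.

\section{Summation Over the Differences}

We say that a random variable has order $1$ if it is distributed as $du+z$, and
order $2$ if it is distributed as $d(u+u')+z$. Here $d$ and $z$ are fixed
integers with $1\le|d|\le3$ and $|z|\le N^{1-\ep/2}$. Such a variable lies in a
single class modulo $W$. The purpose of this section is to show that a sieve
weight may be replaced by $1$ when it is tested against two averages over such
variables.

\begin{lemma}
Let $X$ and $Y$ be independent. Suppose either that both have order $1$ and
$\nu=\nu_0$, or that both have order $2$ and $\nu=\nu_1$. Let $v,v+X$ and $v+Y$
be coprime to $W$. If $|g|,|g'|\le1+\nu_0$ then
\[\frac{W}{N}\sum_{\substack{n\in I\\ n\equiv v\ ({\rm mod}\ W)}}
(\nu(n)-1)\,\E\,g(n+X)g'(n+Y)\ll\delta.\]
\end{lemma}

We take $\tau=t$ and $\lambda=2+\eta$ in the first case, and $\tau=2$ and
$\lambda=3+\eta$ in the second. By (\ref{point}), each value of $X$ or $Y$ has
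probability $O_y(L^{-\lambda})$. Lemma 3 then shows that the event $XY=0$
contributes $O_y(L^{2-\lambda}(\log L)^K)$, so we may discard it.

We substitute $x=n+X+Y$, so that $x$ runs over one class modulo $W$ in
$(N/2,3N]$. For fixed $x$ put $w(a)=1+\nu_0(x-a)$, and let
\[\Delta(a,b)=\nu(x-a-b)-1\]
if $x-a-b\in I$ and $ab\ne0$, with $\Delta(a,b)=0$ otherwise. Consider the
matrix with entries
\[\{\Prob(X=a)w(a)\}^{1/2}\Delta(a,b)\{\Prob(Y=b)w(b)\}^{1/2}.\]
The sum of the $2\tau$-th powers of its singular values is
\[\Gamma(x)=\E\prod_{i\ ({\rm mod}\ 2\tau)}w(Z_i)\Delta(Z_i,Z_{i+1}),\]
where $Z_1,\ldots,Z_{2\tau}$ are independent, and are distributed alternately
as $X$ and $Y$. Its norm is therefore at most $\Gamma(x)^{1/(2\tau)}$, whence
\[|\E\,\Delta(X,Y)g'(x-X)g(x-Y)|\le
\Gamma(x)^{1/(2\tau)}\{\E\,w(X)w(Y)\}^{1/2}.\]
By Lemmas 2 and 3, with (\ref{point}) for the event $X=Y$, the mean over $x$ of
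$\E\,w(X)w(Y)$ is $O(1)$. By H\"older's inequality it now suffices to show that
the mean of $\Gamma(x)$ is $O(y^{-1/3})$.

We fix non-zero values of the $Z_i$ and sum over $x$. Suppose first that the
$4\tau$ numbers
\begin{equation}\label{forms}
Z_i,\qquad Z_i+Z_{i+1}
\end{equation}
are distinct. The conditions $x-Z_i-Z_{i+1}\in I$ confine $x$ to an interval.
We multiply out the factors $1+\nu_0$ and $\nu-1$, and apply Lemma 3 on this
interval to each term. The main terms cancel. In the difference of any two of
the forms (\ref{forms}) some $Z_i$ has coefficient $\pm1$. Thus, on fixing all
but one of the underlying copies of $u$, we see from Lemma 2 that the error
terms have expectation $O(y^{-1/3})$.

There remain $O(1)$ patterns of equalities among the numbers (\ref{forms}).
Suppose that a pattern leaves $4\tau-\kappa$ distinct values, and that its
equations have rank $\rho\ge1$. Then $\rho$ of the $Z_i$ are determined by the
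others, so by Lemma 3 the pattern contributes
\begin{equation}\label{degen}
O_y(L^{\kappa-\lambda\rho}(\log L)^K).
\end{equation}
We claim that $\kappa<\lambda\rho$.

Let $z_i$ be the image of $Z_i$ in the space of rational linear forms modulo
the equations of the pattern. This space has dimension $2\tau-\rho$. No $z_i$
vanishes, since the $Z_i$ take non-zero values, and forms (\ref{forms}) with
different images take different values. There are $2\tau-\rho-1$ indices $i>1$
for which $z_i$ lies outside the span of $z_1,\ldots,z_{i-1}$. For each of
these, $z_i$ and $z_{i-1}+z_i$ are two distinct vectors which lie in the span
of $z_1,\ldots,z_i$ but not in the previous span. Including $z_1$ we obtain
$4\tau-2\rho-1$ distinct images, whence
\[\kappa\le2\rho+1\le3\rho.\]
This proves the claim in the second case.

The count just made did not use $Z_{2\tau}+Z_1$. If some $Z_i+Z_{i+1}$ takes a
value shared by none of the other forms, we may renumber cyclically so that it
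is this one, and we find that $\kappa\le2\rho$. Otherwise at least $2\tau$
forms take repeated values, so that $\kappa\ge\tau$ and $\rho\ge(\tau-1)/2$. In
the first case we therefore always have
\[\kappa\le\Big(2+\frac{2}{t-1}\Big)\rho<(2+\eta)\rho.\]
Thus (\ref{degen}) tends to zero, and Lemma 4 is proved. It is at this point
that $\eta$ has to be positive.

\section{A Mean Square Bound}

Since $6|u_0$ we can choose $v_0$ so that the four numbers $v_i=v_0+iu_0$, for
$0\le i\le3$, are coprime to $W$. Let $1_i$ be the characteristic function of
the integers $n\in I$ with $n\equiv v_i\pmod{W}$. Put
\[\theta_i(n)=1_i(n)\frac{\phi(W)}{W}\log n\]
for prime $n$, and $\theta_i(n)=0$ otherwise, and let $f_i=\theta_i-1_i$. For
real functions on $\Z$ we write
\[\ip{g}{g'}=\frac{W}{N}\sum_ng(n)g'(n),\qquad\|g\|^2=\ip{g}{g},\qquad
\widehat{g}(\alpha)=\sum_ng(n)e(n\alpha),\]
and we define measures on $\mathbb{R}/\Z$ by
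\[d\mu_i=\frac{W}{N}|\widehat{f_i}(\alpha)|^2d\alpha.\]
The total mass of $\mu_i$ grows like $L$. We shall see that only a bounded part
of it matters.

Let $(T_dg)(n)=\E\,g(n-du)$. This operator multiplies $\widehat{g}(\alpha)$ by
$T(d\alpha)$, and its adjoint is $T_{-d}$. We set
\[\Phi=1-\Big(1-\frac13\sum_{d=1}^3T_d^2T_{-d}^2\Big)^k.\]
Then $\Phi$ is a combination of shifts by multiples of $W$ of size
$O_k(N^{1-\ep})$, with coefficients of total absolute value $O_k(1)$. Its
multiplier is
\[\Phi(\alpha)=1-\Big(1-\frac13\sum_{d=1}^3|T(d\alpha)|^4\Big)^k\in[0,1].\]

We shall say that $V$ has type $(i,1)$ if it is a linear combination, with
coefficients of total absolute value $O_k(1)$, of functions $\E f_j(n+X)$ in
which $X$ has order $1$ and $v_i+X\equiv v_j\pmod{W}$. Type $(i,2)$ is defined
similarly, with $X$ of order $2$. By (\ref{major}) we have $f_j\ll1+\nu_0$.
Taking $\nu=\nu_0$ for type $(i,1)$ and $\nu=\nu_1$ for type $(i,2)$, we deduce
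from Lemma 4 that
\begin{equation}\label{trans}
\ip{\nu1_i}{V^2}\le\|V\|^2+O_k(\delta),\qquad
\ip{(\nu-1)1_i}{V}\ll_k\delta.
\end{equation}
For the second bound one takes $g'=1$, and lets $Y$ be a copy of $X$.

We apply this first to $V=\Phi f_i$. This has type $(i,2)$, since every term in
the expansion of $\Phi$ contains a factor $T_d^2$. Write
\[m_i=\ip{f_i}{V}=\int\Phi(\alpha)d\mu_i,\]
and note that $\|V\|^2=\int\Phi(\alpha)^2d\mu_i\le m_i$. By (\ref{major}),
\[\frac{(\theta_i-\nu_11_i)^2}{\nu_1}\le6.1\,\theta_i+\nu_11_i,\]
the left side being read as zero where $\nu_1$ vanishes. The prime number
theorem for progressions and Lemma 3 show that $\ip{\theta_i}{1_i}$ and
$\ip{\nu_1}{1_i}$ are both $1+O(\delta)$. Hence Cauchy's inequality and
(\ref{trans}) give
\begin{eqnarray*}
m_i&=&\ip{\theta_i-\nu_11_i}{V}+O_k(\delta)\\
&\le&\{7.1+O(\delta)\}^{1/2}\{m_i+O_k(\delta)\}^{1/2}+O_k(\delta).
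\end{eqnarray*}
Thus $m_i\le7.15$ if $y$ is large enough.

Next, if $V$ has type $(i,1)$, the bound $f_i\ll(1+\nu_0)1_i$ leads in the same
way to
\begin{equation}\label{crude}
\ip{f_i}{V}^2\ll\ip{(1+\nu_0)1_i}{V^2}\ll\|V\|^2+O_k(\delta),
\end{equation}
the constant multiplying $\|V\|^2$ being independent of $k$. For $i\ne j$ we
take
\[V=T_{i-j}(1-\Phi)f_j,\qquad V'=T_{j-i}(1-\Phi)V.\]
These have types $(i,1)$ and $(j,1)$, and $\|V\|^2=\ip{f_j}{V'}$. By Parseval's
identity,
\[\|V'\|^2\le\|V\|^2\max_{0\le s\le1}s(1-s^2/3)^{2k}\ll k^{-1/2}\|V\|^2.\]
On applying (\ref{crude}) to $V'$ we obtain
\[\|V\|^4\ll k^{-1/2}\|V\|^2+O_k(\delta),\]
so that $\|V\|^2\ll k^{-1/2}$ for large $y$. A second application of
(\ref{crude}), this time to $V$, completes the proof of the following.

\begin{lemma}
If $y$ is large enough in terms of $k$ then
\[\int\Phi(\alpha)d\mu_i\le7.15\]
for each $i$, and
\[\ip{f_i}{T_{i-j}(1-\Phi)f_j}\ll k^{-1/4}\qquad(i\ne j).\]
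\end{lemma}

\section{The Major and Minor Arcs}

Our next task is to show that $\mu_i(\cl{E})$ is small. Put
\[S(\alpha)=\sum_{p\in I}e(p\alpha)\log p,\qquad
w(\beta)=\int_N^{2N}e(\beta x)dx.\]

\begin{lemma}
For $P=N^{0.41}$ we have
\[\sum_{q\le P}\ \sum_{\substack{1\le a\le q\\(a,q)=1}}\
\int_{|\beta|\le P/qN}
\Big|S\Big(\frac aq+\beta\Big)-\frac{\mu(q)}{\phi(q)}w(\beta)\Big|^2d\beta
\ll N^{1-\ep/2}.\]
\end{lemma}

Choose a smooth function $\psi$, with $0\le\psi\le1$, which is supported in
$[N,2N]$, equals $1$ on $[N+N^{1-\ep},2N-N^{1-\ep}]$, and satisfies
$\psi^{(j)}\ll_jN^{-j(1-\ep)}$. The arcs are disjoint. Thus the identities of
Parseval and Plancherel allow us to replace $S(\alpha)$ by
$\sum\psi(n)\Lambda(n)e(n\alpha)$, and $w(\beta)$ by
$\int\psi(x)e(\beta x)dx$, at a cost $O(N^{1-\ep}L^2)$. For primitive $\chi$
let
\[\Psi(\chi,\beta)=\sum_n\chi(n)\psi(n)\Lambda(n)e(\beta n),\]
with the integral just mentioned subtracted when $\chi$ is trivial. The
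difference we have to estimate is then
\[\frac{1}{\phi(q)}\sum_{\chi\ ({\rm mod}\ q)}\chi(a)\tau(\overline{\chi})
\Psi(\chi^*,\beta)+O(q^{1/2}L),\]
where $\chi^*$ is the primitive character inducing $\chi$, and
$\tau(\overline{\chi})$ is the Gauss sum. The error contributes $O(P^3L^2/N)$.
We sum over $a$ by orthogonality, and note that $|\tau(\overline{\chi})|^2$ is
at most the conductor. Collecting the characters induced by each $\chi^*$, we
are left with
\begin{equation}\label{chars}
\ll L^2\sum_{q\le P}\ \sum_{\chi\ ({\rm mod}\ q)}
\int_{|\beta|\le P/qN}|\Psi(\chi,\beta)|^2d\beta,
\end{equation}
the sum now being over primitive characters.

By the explicit formula,
\[\Psi(\chi,\beta)=-\sum_{\rho}\int\psi(x)e(\beta x)x^{\rho-1}dx+O(1),\]
where $\rho=\sigma+i\gamma$ runs over the non-trivial zeros of $L(s,\chi)$.
Repeated integration by parts shows that the zeros with
$|\gamma|>N^{2\ep}P/q$ contribute $O(1)$. The terms $O(1)$ are negligible in
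(\ref{chars}). By Plancherel's identity the remaining zeros contribute to the
integral in (\ref{chars}) an amount
\[\ll\int_N^{2N}\Big|\sum_{\rho}x^{\rho-1}\Big|^2dx
\ll\sum_{\rho,\rho'}\frac{N^{\sigma+\sigma'-1}}{1+|\gamma-\gamma'|}
\ll L^2\sum_{\rho}N^{2\sigma-1}.\]

We now use the density theorem of Huxley [9] and Montgomery [13], in the form
recorded in [7; (14)]. If $1/2\le\sigma_0\le1$, the $L$-functions of conductor
at most $Q_0$ have in all
\[O((Q_0^2H)^{(12/5+\ep)(1-\sigma_0)})\]
zeros with $\sigma\ge\sigma_0$ and $|\gamma|\le H$. In each dyadic range for
$q$ we have $Q_0^2H\ll N^{0.822}$, so the number of zeros is
$O(N^{1.98(1-\sigma_0)})$. By the functional equation we need only consider
$\sigma\ge1/2$, and by [14] we always have $\sigma\le7/8$. Hence (\ref{chars})
is $O(N^{1-1/400}L^{O(1)})$, which proves Lemma 6.

We turn to the measure $\mu_i$. We have
\begin{equation}\label{fhat}
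\widehat{f_i}(\alpha)=\frac{\phi(W)}{W^2}\sum_{b\ ({\rm mod}\ W)}
e\Big(-\frac{bv_i}{W}\Big)S\Big(\alpha+\frac bW\Big)-\widehat{1_i}(\alpha).
\end{equation}
Let $Q=N^{2/5}$, and let $\mathfrak{M}$ be the set of points
$\alpha=a/q+\beta$ with $q\le Q$, $(a,q)=1$ and $|\beta|\le Q/qN$.

Suppose first that $\alpha\notin\mathfrak{M}$. Then $W\alpha$ is at distance
more than $Q/N$ from $\Z$, so that $\widehat{1_i}(\alpha)\ll N/Q$. For each $b$
Dirichlet's theorem gives a reduced fraction $a'/q'$, with $q'\le WN/Q$, lying
within $Q/(Wq'N)$ of $\alpha+b/W$. We must have $q'>Q/W$, since otherwise
$\alpha\in\mathfrak{M}$. Vinogradov's estimate [21; Theorem 3.1] now yields
\[S\Big(\alpha+\frac bW\Big)\ll
(Nq'^{-1/2}+N^{4/5}+N^{1/2}q'^{1/2})L^4\ll_yN^{4/5}L^4.\]
By Lemma 1 it follows that
\[\mu_i(\cl{E}\setminus\mathfrak{M})\ll_yN^{3/5}L^8\,{\rm meas}(\cl{E})
\le N^{-1/100}L^8.\]

Now let $\alpha=a/q+\beta\in\mathfrak{M}$. In (\ref{fhat}) we replace
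$S(\alpha+b/W)$ by $\mu(q_b)w(\beta)/\phi(q_b)$, where $q_b$ is the
denominator of $a/q+b/W$. Since $q_b\le Wq$ and $WQ\le P$, Lemma 6 shows that
the error contributes $O_y(N^{-\ep/2})$ to $\mu_i(\cl{E})$. The factor
$\mu(q_b)/\phi(q_b)$ is the mean of $e(n(a/q+b/W))$ over the reduced residues
$n$ modulo $qW$. Hence the first term of (\ref{fhat}) becomes $c_1w(\beta)/W$,
where $c_1$ is the mean of $e(na/q)$ over the reduced residues modulo $qW$ with
$n\equiv v_i\pmod{W}$. By partial summation,
\[\widehat{1_i}(\alpha)=c_2w(\beta)/W+O(Q),\]
where $c_2$ is the same mean without the coprimality condition. The error here
contributes $O_y(Q^4/N^2)$.

Write $a/q=a_1/q_1+a_2/q_2$, where $q_1$ is composed of primes dividing $W$ and
$(q_2,W)=1$. By the Chinese Remainder Theorem,
\[|c_1-c_2|=\frac{\mu^2(q_2)}{\phi(q_2)}\]
if $q_1|W$ and $q_2>1$, while $c_1=c_2$ otherwise. Thus only $W$ fractions
$a_1/q_1$ need be considered. On $\cl{E}$ we have
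$\sum_{d=1}^3|T(d\alpha)|^2\gg1$. Moreover $(q_2,6)=1$, so that for $d\le3$ and
any real $\xi$,
\[\sum_{a_2\ ({\rm mod}\ q_2)}
\Big|T\Big(d\Big(\frac{a_2}{q_2}+\xi\Big)\Big)\Big|^2
\le q_2\,\Prob(q_2|u-u').\]
Since $\int|w(\beta)|^2d\beta=N$, the main terms contribute to $\mu_i(\cl{E})$
an amount
\[\ll\E\sum_{\substack{1<q_2\le Q,\ (q_2,W)=1\\ q_2|u-u'}}
\frac{\mu^2(q_2)q_2}{\phi(q_2)^2}\ll\E\,\sg(u-u')+L\,\Prob(u=u'),\]
by (\ref{prod}). Note that the powers of $W$ have cancelled. Lemma 2 and
(\ref{point}) now give the bound we want.

\begin{lemma}
We have $\mu_i(\cl{E})\ll y^{-1/3}$ for each $i$.
\end{lemma}

\section{Deduction of the Theorems}

We consider
\[\Sigma=\sum_{i\ne j}\ip{\theta_i}{T_{i-j}\theta_j},\]
which counts, with weights, pairs of primes in $I$ differing by $u$, $2u$ or
$3u$. The functions $T_{i-j}1_j$ and $1_i$ agree except within $3N^{1-\ep}$ of
the ends of $I$. The prime number theorem for progressions therefore gives
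\[\Sigma=12+\sum_{i\ne j}\ip{f_i}{T_{i-j}f_j}+O(\delta).\]
By Lemma 5 we may replace $f_j$ here by $\Phi f_j$, with an error
$O(k^{-1/4})$. If ${\bf f}(\alpha)$ is the column vector with entries
$\widehat{f_i}(\alpha)$, then
\[\sum_{i\ne j}\ip{f_i}{T_{i-j}\Phi f_j}=\frac{W}{N}\int_0^1
\Phi(\alpha)\,{\bf f}(\alpha)^*M(\alpha){\bf f}(\alpha)\,d\alpha.\]
The eigenvalues of $M(\alpha)$ are at least $-2/5$ off $\cl{E}$, and at least
$-1$ on $\cl{E}$. The last expression is therefore at least
\[-\frac25\sum_{i=0}^3\int\Phi(\alpha)d\mu_i-\sum_{i=0}^3\mu_i(\cl{E}).\]
Since $12-\frac25\times4\times7.15=0.56$, Lemmas 5 and 7 show that
\[\Sigma\ge0.56+O(k^{-1/4})+O(\delta).\]
We fix $k$, and then $y$, so large that $\Sigma\ge1/2$ for all large $N$. By
(\ref{point}), any one pair of primes contributes $O_y(1/(N\#\cl{H}))$ to
$\Sigma$. Theorem 3 follows.

For Theorem 1 we take $\cl{H}=\{5^ch:0\le c\le(\log N)^{1/2}\}$ and let $N$
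tend to infinity. (Clearly $5$ may be replaced by any integer greater than $1$
and coprime to $6$.) For Theorem 2 we take $N=x^{1000}$. If $x$ is large there
are fewer than $(\log N)^{\eta}$ exceptional integers $h\le x$, since otherwise
we could apply Theorem 3 to the set of exceptions. It remains to establish
Lemma 1.

\section{Proof of Lemma 1}

The lemma reflects Rudolph's theorem [18] on measures invariant under
multiplication by $2$ and $3$. Like Host [8] and Bourgain, Lindenstrauss,
Michel and Venkatesh [2], we rely on the fact that the powers of one of these
primes form a subgroup of bounded index modulo powers of the other. No ergodic
theory will be needed, however.

Let $M_1(\alpha)$ and $\cl{E}_1$ be defined with $g_1^ag_2^b$ in place of $u$.
Then $M(\alpha)$ is a mean of the matrices $M_1(h\alpha)$, so that
$\alpha\in\cl{E}$ implies $h\alpha\in\cl{E}_1$ for some $h\le N^{\ep}$. It is
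therefore enough to show that
\begin{equation}\label{goal}
{\rm meas}(\cl{E}_1)\ll_yN^{-0.615}.
\end{equation}

For $\sigma\subseteq\cl{T}$ let ${\bf e}(\sigma)\in\mathbb{C}^3$ be the mean of
\[\big(e(g_1^ag_2^b\alpha),\,e(2g_1^ag_2^b\alpha),\,
e(3g_1^ag_2^b\alpha)\big)\]
over $(a,b)\in\sigma$. Let ${\bf e}_i$ be the function on $\cl{T}$ which takes
the value ${\bf e}(\cl{B})$ on each box $\cl{B}$ of size $D_i$. The partitions
into boxes are nested, so the differences ${\bf e}_i-{\bf e}_{i+1}$ are
orthogonal, and their mean squares sum to at most $3$. Thus for each $\alpha$
there is an index $i<R$ for which
\begin{equation}\label{energy}
\frac{1}{\#\cl{T}}\sum_{\cl{T}}|{\bf e}_i-{\bf e}_{i+1}|^2\le\frac3R.
\end{equation}
We fix $i$, and consider those $\alpha\in\cl{E}_1$ which satisfy
(\ref{energy}).

Put $D=D_i$, $D'=D_{i+1}$ and $s=D/\ep$. From now on all boxes have size $D'$.
The set $\cl{T}$ consists of $n=n_0D_R/D'$ rows of boxes, which we order by
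increasing $b$. Each row has at most $n$ boxes, and there are at least $n^2/2$
boxes in all. Moreover $G^{nD'}\gg_yN^{1-3\ep}$.

Each box is divided into horizontal strips by the conditions
$jDB<b\le(j+1)DB$. We select the strips for which $j$ is a multiple of $1/\ep$,
so that there are $D'/s$ selected horizontal strips in each box. Vertical
strips $jDA<a\le(j+1)DA$ are selected in the same way.

Now fix a row, and choose one box from each of the rows below it. Let $\cl{F}$
consist of the selected horizontal strips of the chosen boxes, together with
the selected vertical strips of all the boxes in the fixed row. We claim that
there is a number $J\gg_yG^{s-D}$, with implied constant independent of the
$D_i$, such that
\begin{equation}\label{peel}
\int_0^1\prod_{j=1}^l\frac{|{\bf e}(\sigma_j)|^2}{3}\,d\alpha\le J^{-l}
\end{equation}
for any distinct strips $\sigma_1,\ldots,\sigma_l\in\cl{F}$.

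Number the strips so that the horizontal ones come first, in order of
increasing $b$, followed by the vertical ones in order of increasing $a$. Let
$u_j=g_1^ag_2^b$, with $(a,b)$ chosen uniformly from $\sigma_j$, independently
for each $j$. The integral in (\ref{peel}) is a mean of probabilities
\[\Prob(d_1u_1+\ldots+d_lu_l=z)\]
with $d_j\in\{1,2,3\}$ and $z\in\Z$. Suppose that $\sigma_j$ is horizontal, and
is given by $b_0<b\le b_0+DB$. On all later strips we have $b>b_0+sB$, so the
equation requires that
\[d_1u_1+\ldots+d_ju_j\equiv z\pmod{g_2^{\,b_0+sB}}.\]
Given $u_1,\ldots,u_{j-1}$ and the exponent $b$ of $u_j$, this determines
$d_jg_1^a$ modulo $g_2^{(s-D)B}$, which is a power of $3$ no smaller than
$G^{s-D}$. The order of $g_1$ modulo $3^f$ is $\gg_m3^f$, and $a$ runs over
$D'A\ge G^s$ consecutive integers. Hence the congruence has conditional
probability at most $1/J$, for a suitable $J$. If $\sigma_j$ is vertical then
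so are all later strips, and the same argument applies with the primes $2$ and
$3$ interchanged. On multiplying the conditional probabilities we obtain
(\ref{peel}).

We use this to bound an exponential moment. For a box $\cl{B}$ let
$\Pi(\cl{B})$ and $\Pi'(\cl{B})$ be the products of $1+J|{\bf e}(\sigma)|^2/3$
over its selected horizontal and vertical strips respectively. For the $x$-th
row put
\[Z_x(\alpha)=\prod_{x'<x}\big\{\mbox{mean of }\Pi(\cl{B})
\mbox{ over row }x'\big\}\prod_{\cl{B}\ {\rm in\ row}\ x}\Pi'(\cl{B}).\]
This is a mean, over families $\cl{F}$ as above, of
$\prod_{\sigma\in\cl{F}}(1+J|{\bf e}(\sigma)|^2/3)$. Each family has at most
$2nD'/s$ members. Multiplying out and using (\ref{peel}), we find that
\begin{equation}\label{moment}
\int_0^1Z_x(\alpha)d\alpha\le4^{nD'/s}.
\end{equation}

We proceed to show that, for each of our points $\alpha$, some $Z_x(\alpha)$ is
large. The matrix $M_1(\alpha)$ is the mean of the corresponding matrices for
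the individual boxes. These have eigenvalues at least $-1$, and at least
$-3\ep$ when $|{\bf e}(\cl{B})|\le\ep$. Since $\alpha\in\cl{E}_1$, a proportion
at least $2/5-3\ep$ of the boxes must have $|{\bf e}(\cl{B})|>\ep$.

Call a selected strip $\sigma\subset\cl{B}$ irregular if
$|{\bf e}(\sigma)-{\bf e}(\cl{B})|>\ep/2$. Every strip is a union of boxes of
the smaller size $D$, and the selected strips in either direction cover a
proportion $\ep$ of $\cl{T}$. It follows from (\ref{energy}) and Cauchy's
inequality that in either direction a proportion at most $12/(R\ep^3)$ of the
selected strips are irregular. Call $\cl{B}$ good if $|{\bf e}(\cl{B})|>\ep$
and if, in each direction, a proportion at most $\ep$ of its selected strips
are irregular. The latter condition fails for a proportion at most
$24/(R\ep^4)=\ep$ of the boxes. There are therefore at least $(2/5-4\ep)n^2/2$
good boxes.

A selected strip of a good box has $|{\bf e}(\sigma)|\ge\ep/2$ unless it is
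irregular. If $D_0$ is large enough then $J\ep^2/12\ge G^{s-2D}$, so that for
good boxes
\begin{equation}\label{good}
\Pi(\cl{B}),\ \Pi'(\cl{B})\ge G^{(s-2D)(1-\ep)D'/s}\ge G^{(1-3\ep)D'}.
\end{equation}

We discard the rows which contain fewer than $\ep n$ good boxes. Suppose that
the remaining rows, taken in order, contain $k_1,k_2,\ldots$ good boxes, and
let $\rho=\max_j(k_j+j-1)$. Then $1\le k_j\le\rho-j+1$ for each $j$, whence
\[\frac{\rho(\rho+1)}{2}\ge\sum_jk_j\ge\Big(\frac25-6\ep\Big)\frac{n^2}{2}.\]
Since $\sqrt{0.394}>0.627$, we have $\rho\ge0.62n$ for large $N$. Let $x$ be a
row at which the maximum is attained, the $j$-th of those remaining. It has
$k_j$ good boxes, and below it there are $j-1$ rows in which a proportion at
least $\ep$ of the boxes are good. All factors in $Z_x(\alpha)$ are at least
$1$, so (\ref{good}) gives
\[Z_x(\alpha)\ge\ep^nG^{0.62(1-3\ep)nD'}.\]

For large $D_0$ we have $\ep^{-n}4^{nD'/s}\le G^{\ep nD'}$. On comparing our
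lower bound with (\ref{moment}), and summing over the $n$ rows, we see that the
points $\alpha$ under consideration have measure at most
\[nG^{-0.617nD'}\ll_yLN^{-0.617(1-3\ep)}\ll N^{-0.615}.\]
There are only $R$ choices for the index $i$. This establishes (\ref{goal}),
and with it Lemma 1.

\end{document}
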